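\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\renewcommand{\epsilon}{\varepsilon}

\title{Points of bounded height on curves of positive genus, polynomially in the degree and without descent}
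\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a plane curve over $\QQ$ of degree $d$, positive geometric genus and height $H$ has at most $B^\epsilon(dH)^{A}$ rational points of height at most $B$, where $A$ is polynomial in $d$ and $1/\epsilon$. For general curves, earlier bounds of this kind pass through the Mordell--Weil rank, and their exponent $A$ is at least exponential in the genus. Our proof uses neither descent nor the Mordell--Weil theorem. We represent divisor classes by points of small height over number fields of small discriminant, and then count number fields. The method also gives an analogue for Picard groups of Minkowski's theorem on generators of the class group.
\end{abstract}

\section{Introduction}

The height of a point of $\PP^2(\QQ)$ is the largest absolute value of its coordinates, after these are scaled to be coprime integers. For a plane curve $C$ we consider the counting function
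\[
N(C;B)=\#\{P\in C(\QQ)\mid P\text{ has height at most }B\}.
\]
The determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB} bounds this quantity in terms of the degree $d$ of $C$. Refining work of Walsh \cite{Walsh}, Castryck, Cluckers, Dittmann and Nguyen \cite[Thm.\,2]{CCDN} proved that every integral plane curve satisfies
\begin{equation}\label{eq: ccdn}
N(C;B)\ll d^4B^{2/d}
\end{equation}
with an absolute constant. Vermeulen \cite{Ver} obtained bounds polynomial in $d$ over $\FF_q(t)$, and Paredes and Sasyk \cite{PS} treated all global fields. Binyamini, Cluckers and Novikov \cite{BCN} replaced $d^4$ by $d^2$ at the cost of a power of $\log B$. Polynomial dependence on the degree is what makes these estimates useful in the dimension growth problem.

The exponent $2/d$ is attained by rational curves. In positive genus one expects $O_{d,\epsilon}(B^\epsilon)$ points, a conjecture which goes back to Schmidt \cite{Sch92} in the case of integral points. The known results that take advantage of positive genus depend on the rank $r$ of the Jacobian, or on a descent. This is so for the savings over $2/d$ in \cite{EV,HV,HBT}, and for the bound $c(g)^{1+r}$ of Dimitrov, Gao and Habegger \cite{DGH} in genus $g\geq2$.

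At this point the polynomial dependence on $d$ is lost. Over $\FF_q(t)$ the rank is controlled by the degree of the conductor \cite{Ogg}, but over $\QQ$ the corresponding bound of Mestre \cite{Mestre} is conditional. The unconditional bounds \cite{OT,Rem10} use class groups of division fields, whose degree is in general at least exponential in $g$. Thus, for an equation with coefficients at most $H\geq3$ and with finitely many rational solutions, R\'emond \cite{Rem10} bounds the number of solutions by $\exp(5^{d^4}\log H\log\log H)$. His later bound \cite{Rem11} is a power of $H$, again with an exponent growing at least exponentially in $d$.

This article gives a way of using positive genus which is polynomial in $d$. Throughout, $C\subseteq\PP^2_\QQ$ is a geometrically integral curve of degree $d$ and geometric genus $g\geq1$, defined by a form whose coefficients are integers of absolute value at most $H$. Our main result is the following.

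\begin{theorem}\label{thm: main}
There is an absolute constant $c$ such that for all $B\geq1$ and all real $\ell\geq\log(dH)$,
\[
N(C;B)\leq\exp\left(c\left(\sqrt{\frac{d^3\ell\log B}{g}}+\frac{d^2\ell}{g}\right)\log^4\left(d+\frac{\log B}{\ell}\right)\right).
\]
\end{theorem}

A statement for algebraic points of any degree is given in Theorem \ref{thm: classes}. A suitable choice of $\ell$ puts Theorem \ref{thm: main} in a more familiar form.

\begin{corollary}\label{cor: epsilon}
There is an absolute constant $c$ such that for all $B\geq1$ and $0<\epsilon\leq1$,
\[
N(C;B)\leq B^\epsilon(dH)^{A},\qquad A=c\,\frac{d^3\log^8(d/\epsilon)}{g\epsilon}.
\]
\end{corollary}

For smooth curves $g$ is of order $d^2$, so $A$ is linear in $d$ up to logarithms. To our knowledge no exponent $A$ subexponential in $g$ was available before for general curves, even for one fixed $\epsilon<2/d$.

Because the dependence on $d$ is polynomial, we can combine Theorem \ref{thm: main} with \eqref{eq: ccdn} and remove the degree from the exponent.

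\begin{corollary}\label{cor: uniform}
There is an absolute constant $c$ such that for $B\geq3H$ and $\tau=\log(3H)/\log B$,
\[
N(C;B)\leq c\,d^4B^{c\,\tau^{1/5}\log^5(2/\tau)}.
\]
\end{corollary}

For instance, every curve of positive genus with $\log(3H)\leq\sqrt{\log B}$ has at most $d^4\exp((\log B)^{9/10+o(1)})$ points of height at most $B$, uniformly in $d$. An exponent $A$ that is exponential in $d^2$ would give only a power of $1/\log(2/\tau)$ in Corollary \ref{cor: uniform}.

These results do not prove the conjectured bound $O_{d,\epsilon}(B^\epsilon)$, since they say nothing new when $H$ is as large as $B$. For one fixed curve and $B\to\infty$ they are also weaker than the theorems of N\'eron and Faltings. Their content is the dependence on the curve.

Behind the counting lies a structural fact. Write the affine equation of $C$ as $f(x,y)=0$ and let $X$ be the normalization of $C$. We call a point of $X$ \emph{exceptional} if it is a pole of $x$ or $y$, or a zero of $\partial f/\partial y$. There are at most $3d^2$ such points. Let $\Pic X$ be the group of divisors defined over $\QQ$ modulo linear equivalence, and let $h_W$ be the absolute logarithmic Weil height.

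\begin{theorem}\label{thm: generators}
There is an absolute constant $c$ with the following property. The group $\Pic X$ is generated by the exceptional points together with the closed points $(\xi,\eta)$ for which the degree $m$ and the discriminant $\Delta$ of $\QQ(\xi,\eta)$ satisfy
\[
m\,h_W(1:\xi:\eta)\leq c(m+d^3)\log(dH),\qquad
\log|\Delta|\leq c(m+d^3)\log(dH)+4m\log m.
\]
\end{theorem}

No bound on $m$ is asserted. The generators with $m\geq d^3$ have absolute logarithmic height $O(\log(dH))$ and root discriminant $(mdH)^{O(1)}$.

The proof of Theorem \ref{thm: main} has three steps. First we pass an auxiliary curve of large degree and small height through a given point. The point absorbs almost all of the height in the arithmetic B\'ezout inequality. Hence the residual intersection has degree and total height of order $\sqrt{\log B}$, up to factors depending on $d$ and $\ell$, and it still determines the class of the point. There are far too many divisors of this degree and height to count them directly. In the second step we show that a point whose residue field has large discriminant can be replaced, up to linear equivalence, by a cheaper divisor. Finally we count the remaining divisors with Couveignes' bound for the number of number fields \cite{Cou}, which is the only deep input.

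The first step is modelled on Minkowski's treatment of ideal classes and on Faltings' construction of effective divisors on arithmetic surfaces \cite{Fal}. The second was suggested by the adjunction formula, which relates the discriminant of a horizontal divisor to its self-intersection; see Vojta \cite{Voj}. Soul\'e \cite{Sou} also studies heights of algebraic points on curves through the geometry of numbers. We work directly with polynomials and need no Arakelov theory.

\paragraph{Notation.} All constants implied by $O$ and $\ll$ are absolute. For a polynomial $U$, we let $\|U\|$ be the sum of the absolute values of its coefficients. Integrals are over the unit circle $|z|=1$ with its probability measure. For a number field $F$ we write $\Delta_F$ for the discriminant, and $\sigma$ runs over the embeddings $F\to\CC$. The denominator of $\alpha\in F$ is the integral ideal $\fb_\alpha=(1,\alpha)^{-1}$, and
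\[
h_F(\alpha)=\log\Nm\fb_\alpha+\sum_\sigma\log\max(1,|\sigma\alpha|)=[F:\QQ]\,h_W(\alpha).
\]
If $G\in\ZZ[x]$ is non-zero, then the sum of $h_W$ over its roots is at most $\int\log|G(z)|$, with equality when $G$ is primitive.

\section{Preliminary estimates}

\paragraph{Counting in number fields.} Let $F$ be a number field of degree $m$.

\begin{lemma}\label{lem: box}
Let $\fc$ be a non-zero fractional ideal of $F$, and let $r_\sigma>0$ satisfy $r_{\bar\sigma}=r_\sigma$. Put $V=\prod_\sigma r_\sigma/\Nm\fc$, and let $\mathcal B$ be the set of $\alpha\in\fc$ with $|\sigma\alpha|\leq r_\sigma$ for all $\sigma$. If $V\geq1$ then $\#\mathcal B\leq5^mV$. If $V\geq|\Delta_F|^{1/2}$ then $\mathcal B$ has a non-zero element.
\end{lemma}
\begin{proof}
The second statement is Minkowski's theorem. For the first, put $Q=V^{1/m}\geq1$. Take as real coordinates the real embeddings and the real and imaginary parts of one embedding from each complex pair. Cut the range $[-r_\sigma,r_\sigma]$ of each coordinate into $\lceil4Q\rceil\leq5Q$ equal intervals. If $\alpha,\alpha'\in\mathcal B$ lie in the same cell, then $|\sigma(\alpha-\alpha')|<r_\sigma/Q$ for all $\sigma$. Hence $|\Nm(\alpha-\alpha')|<\Nm\fc$, and so $\alpha=\alpha'$.
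\end{proof}

\begin{lemma}\label{lem: elements}
For $t\geq0$, at most $\exp(O(t+m))$ elements $\alpha\in F$ satisfy $h_F(\alpha)\leq t$.
\end{lemma}
\begin{proof}
The ideal $\fb_\alpha$ has norm at most $e^t$, which leaves at most $e^{2t}\zeta_F(2)\leq e^{2t}\zeta(2)^m$ possibilities. The non-negative integers $t_\sigma=\lceil\log\max(1,|\sigma\alpha|)\rceil$ have sum at most $t+m$, which leaves at most $2^{t+2m}$ possibilities. Once these data are fixed, apply Lemma \ref{lem: box} with $\fc=\fb_\alpha^{-1}$ and $r_\sigma=e^{t_\sigma}$. Here $1\leq V\leq e^{t+m}$.
\end{proof}

We need a count of number fields which is uniform in the degree.

\begin{theorem}[Couveignes]\label{thm: couveignes}
For $m\geq1$ and $D\geq1$, the number of isomorphism classes of number fields $F$ of degree $m$ with $|\Delta_F|\leq D$ is at most
\[
\exp\big(O\big(\log^3(2m)\,(m\log(2m)+\log D)\big)\big).
\]
\end{theorem}

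For $m$ larger than an absolute constant this is \cite[Thm.\,2]{Cou}. For bounded $m$ it follows from Schmidt's bound $O_m(D^{(m+2)/4})$ \cite{Sch95}.

\paragraph{Heights of divisors.} Let $d_1$ and $d_2$ be the degrees of $f$ in $x$ and in $y$. Since $g\geq1$, we have $2\leq d_1,d_2\leq d$ and $d\geq3$. Fix a real number $\ell\geq\log(dH)$. Then
\[
\ell>1,\qquad d\leq e^\ell,\qquad\|f\|\leq(d+1)^2H\leq e^{3\ell}.
\]
Let $D_x$ and $D_y$ be the polar divisors of $x$ and $y$ on $X$. They have degrees $d_2$ and $d_1$. The function $\partial f/\partial y$ has at most $2d_1d_2$ zeros, so there are indeed at most $3d^2$ exceptional geometric points.

For a closed point $R$ of $X$ with residue field $F_R$, put $\Delta_R=\Delta_{F_R}$ and
\[
h(R)=h_{F_R}(x(R)),\qquad h'(R)=h_{F_R}(y(R)),
\]
where the value $\infty$ has height $0$. Extend $h$ and $h'$ linearly to divisors. Thus $h(E)$ is the sum of $h_W(x(P))$ over the geometric points $P$ of $E$, with multiplicities.

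Suppose that $R$ is not exceptional, and write $\xi=x(R)$ and $\eta=y(R)$. Then $(\xi,\eta)$ is a smooth point of $C$, so $F_R=\QQ(\xi,\eta)$. The geometric points of $R$ are the distinct points $R_\sigma=(\sigma\xi,\sigma\eta)$, and $x-\sigma\xi$ is a uniformizer at $R_\sigma$.

\begin{definition}
The \emph{weight} of a divisor $E$ is $w(E)=d\,h(E)+\ell\deg E$.
\end{definition}

Every closed point has weight at least $\ell$. We will use the following form of the arithmetic B\'ezout inequality.

\begin{lemma}\label{lem: bezout}
Let $U\in\ZZ[x,y]$ have degree at most $a$ in $x$ and at most $b$ in $y$, and suppose that $U$ is not identically zero on $X$. Then $Z(U)=\dv U+aD_x+bD_y$ is effective, and
\[
h(Z(U))\leq3b\ell+d_2\int\log\|U(z,\cdot)\|.
\]
\end{lemma}
\begin{proof}
Effectivity follows by considering each monomial of $U$. Let $f_0(x)$ be the coefficient of $y^{d_2}$ in $f$. Let $G\in\ZZ[x]$ be the Sylvester resultant of $f$ and $U$ with respect to $y$, formed with the degrees $d_2$ and $b$. Then
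\[
G=f_0^{\,b}\,\Nm_{\QQ(X)/\QQ(x)}(U)\neq0.
\]
For $z\in\overline\QQ$, extend $\ord_z$ to an algebraic closure of $\overline\QQ(x)$, and let $y_i$ be the roots of $f$ there. Since $x-z$ does not divide $f$, Gauss's lemma gives $\ord_zf_0=\sum_i\max(0,-\ord_zy_i)$. Hence $\dv f_0=x_*D_y$ on the affine line, and therefore $\dv G=x_*Z(U)$ on the affine line.

It follows that $h(Z(U))\leq\int\log|G(z)|$. Bounding the Sylvester determinant by the product of the norms of its rows gives $|G(z)|\leq\|f\|^b\|U(z,\cdot)\|^{d_2}$ for $|z|=1$.
\end{proof}

\section{Points of bounded height on curves}

\paragraph{Residual divisors.} We first trade height for degree. The square root in the following lemma is the source of the square root in Theorem \ref{thm: main}.

\begin{lemma}\label{lem: residual}
Let $E$ be a sum of distinct non-exceptional closed points, with $\deg E=k\geq1$, $h(E)\leq T$ and $h'(E)\leq T'$. Then there is an effective divisor $E_1$ such that
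\[
E+E_1\sim nD_x+(d_2-1)D_y,\qquad
w(E_1)\ll\sqrt{d\ell(kT+d^2T')}+(k+d^2)\ell,
\]
where the integer $n$ depends only on $f$, $\ell$, $k$, $T$ and $T'$.
\end{lemma}
\begin{proof}
Let $M=(n+1)d_2$ be the least multiple of $d_2$ which is at least
\[
2k+\sqrt{d(kT+d^2T')/\ell}.
\]
Put
\[
A=\frac{k\log(5M)+n\,h(E)+d_2\,h'(E)}{M-k},\qquad S=\lfloor e^A\rfloor\geq1.
\]
Consider the $(S+1)^M$ polynomials $s$ of degree at most $n$ in $x$ and at most $d_2-1$ in $y$, with coefficients in $\{0,\dots,S\}$. For a point $R=(\xi,\eta)$ of $E$, the value $s(R)$ lies in $\fb_\xi^{-n}\fb_\eta^{-(d_2-1)}$ and satisfies
\[
|\sigma s(R)|\leq MS\max(1,|\sigma\xi|)^n\max(1,|\sigma\eta|)^{d_2-1}.
\]
By Lemma \ref{lem: box}, the number of possible tuples $(s(R))_{R\in E}$ is at most
\[
(5MS)^k\exp\big(n\,h(E)+d_2\,h'(E)\big)=S^ke^{(M-k)A}<(S+1)^M.
\]
So two of the polynomials agree on $E$. Their difference $U$ vanishes on $E$ and has $\|U\|\leq Me^A$. It is not identically zero on $X$, because its degree in $y$ is less than $d_2$.

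Form $Z(U)$ with $a=n$ and $b=d_2-1$. Then $E_1=Z(U)-E$ is effective, lies in the required class, and has degree at most $M+d^2$. By Lemma \ref{lem: bezout},
\[
h(E_1)\leq3d\ell+d\log M+d_2A-h(E).
\]
The main terms now cancel. Indeed $d_2n\leq M$ and $M\geq2k$, so that
\[
\frac{d_2n}{M-k}-1\leq\frac{k}{M-k}\leq\frac{2k}{M}\leq1.
\]
We obtain
\[
h(E_1)\leq3d\ell+2d\log(5M)+\frac{2(kT+d^2T')}{M}.
\]
Since $\log(5M)\leq\log(5d^2)+M/d^2\ll\ell+M/d^2$, it follows that
\[
w(E_1)\ll\frac{d(kT+d^2T')}{M}+(M+d^2)\ell.
\]
The lemma follows from the choice of $M$.
\end{proof}

\paragraph{Lowering the discriminant.} The general bound for $\log|\Delta_R|$ is of the order of the product of the degree and the height of $R$. We show that, modulo linear equivalence, only points with a nearly linear bound are needed.

\begin{definition}
A closed point $R$ of degree $m$ is \emph{small} if it is exceptional or if
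\[
\log|\Delta_R|\leq22\,w(R)+4m\log m.
\]
\end{definition}

\begin{lemma}\label{lem: discriminant}
If the closed point $R$ is not small, then there is an effective divisor $R'$ with
\[
R'\sim R+(d_2-1)D_y,\qquad w(R')\leq w(R)-d\ell.
\]
\end{lemma}
\begin{proof}
Write $R=(\xi,\eta)$, $F=F_R$, $m=\deg R$, $\fb=\fb_\xi$ and $M_\sigma=\max(1,|\sigma\xi|)$. Let $\fd$ be the different of $F$. Define $\rho>0$ by
\[
\rho^m=e^{d_1h(R)}|\Delta_F|^{-1/2}.
\]
Since $R$ is not small and $w(R)=d\,h(R)+m\ell$, we have
\begin{equation}\label{eq: rho}
\log\rho\leq-11\ell-2\log m.
\end{equation}
Apply Lemma \ref{lem: box} with $\fc=\fb^{d_1}\fd^{-1}$ and $r_\sigma=\rho M_\sigma^{-d_1}$. Here $V=|\Delta_F|^{1/2}$, so there is a non-zero $\alpha\in\fb^{d_1}\fd^{-1}$ with $|\sigma\alpha|\leq\rho M_\sigma^{-d_1}$ for all $\sigma$. Put $q(y)=f(\xi,y)/(y-\eta)\in F[y]$, write $q_\sigma=\sigma(q)$, and consider
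\[
u=\sum_\sigma\sigma(\alpha)\,\frac{q_\sigma(y)}{x-\sigma\xi}\in\QQ(x)[y].
\]
We will take $R'=\dv u+R+(d_2-1)D_y$.

We first locate the poles of $u$ on $X$. Write $f(x,y)=f(\sigma\xi,y)+(x-\sigma\xi)r_\sigma^*(x,y)$, where $r_\sigma^*$ is a polynomial of degree at most $d_2$ in $y$. On $X$ we have two expressions for the same function,
\[
K_\sigma=\frac{q_\sigma(y)}{x-\sigma\xi}=-\frac{r_\sigma^*(x,y)}{y-\sigma\eta}.
\]
At a geometric point with $x\neq\sigma\xi$, the first expression shows that the pole of $K_\sigma$ is bounded by $(d_2-1)D_y$. At a point with $x=\sigma\xi$ and $y\neq\sigma\eta$, including the case $y=\infty$, the second expression shows the same. The only remaining point is $R_\sigma$. There $K_\sigma$ has a simple pole, because $q(\eta)=(\partial f/\partial y)(\xi,\eta)\neq0$.

The points $R_\sigma$ are distinct and lie outside $D_y$, and $\alpha\neq0$. Hence $u$ has a simple pole at each $R_\sigma$, and in particular $u\neq0$. It follows that $R'$ is an effective divisor in the required class, and
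\begin{equation}\label{eq: degree}
\deg R'\leq m+dd_2.
\end{equation}

Next we clear denominators. By Gauss's lemma,
\[
p(x)=\Nm\fb\cdot\prod_\sigma(x-\sigma\xi)
\]
is a primitive polynomial in $\ZZ[x]$, so $\int\log|p(z)|=h(R)$. Gauss's lemma also shows that $p(x)/(x-\xi)$ has integral coefficients in $F$, and that $q$ has coefficients in $\fb^{-d_1}$. Therefore $\alpha\,q(y)p(x)/(x-\xi)$ has coefficients in $\fd^{-1}$, and
\[
U=p(x)u=\Tr_{F/\QQ}\left(\alpha\,q(y)\,\frac{p(x)}{x-\xi}\right)\in\ZZ[x,y].
\]

We now estimate the size of $U$. If $f(\sigma\xi,y)=\sum_ic_iy^i$, then the coefficient of $y^j$ in $q_\sigma$ is
\[
\sum_{i>j}c_i(\sigma\eta)^{i-j-1}=-\sum_{i\leq j}c_i(\sigma\eta)^{i-j-1},
\]
where the second form applies when $\eta\neq0$. Using the first form when $|\sigma\eta|\leq1$ and the second otherwise, we find $\|q_\sigma\|\leq d\|f\|M_\sigma^{d_1}\leq e^{4\ell}M_\sigma^{d_1}$. Hence for $|z|=1$,
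\[
\|u(z,\cdot)\|\leq\rho\,e^{4\ell}\sum_\sigma|z-\sigma\xi|^{-1}\leq\rho\,e^{4\ell}\Big(\sum_\sigma|z-\sigma\xi|^{-1/2}\Big)^2.
\]
For every $\beta\in\CC$ we have $\int|z-\beta|^{-1/2}\leq2$. To see this, let $\beta_0$ be a point of the circle closest to $\beta$. Then $|z-\beta|\geq|z-\beta_0|/2$, while $\int|z-\beta_0|^{-1/2}\leq\sqrt2$ because $|e^{i\theta}-1|\geq2|\theta|/\pi$ for $|\theta|\leq\pi$. By concavity of the logarithm and \eqref{eq: rho},
\[
\int\log\|U(z,\cdot)\|\leq h(R)+\log\rho+4\ell+2\log(2m)\leq h(R)-5\ell.
\]
Lemma \ref{lem: bezout} with $a=m$ and $b=d_2-1$ now gives
\[
h(Z(U))\leq d_2h(R)-2d_2\ell.
\]

Finally, $Z(U)=R'-R+(\dv p+mD_x)$. The divisor $\dv p+mD_x$ is the pullback under $x$ of the divisor of zeros of $p$, so it has height $d_2h(R)$. Thus $h(R')\leq h(R)-2d_2\ell$. Together with \eqref{eq: degree}, this gives $w(R')\leq w(R)-dd_2\ell$.
\end{proof}

\begin{proposition}\label{prop: reduction}
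Let $E$ be an effective divisor. There are an effective divisor $E'$ supported on small points and an integer $b$ such that
\[
E'\sim E+bD_y,\qquad w(E')\leq w(E),\qquad0\leq b\leq w(E)/\ell.
\]
\end{proposition}
\begin{proof}
As long as the divisor contains a point $R$ which is not small, replace one copy of $R$ by the divisor $R'$ of Lemma \ref{lem: discriminant}. Each replacement lowers the weight by at least $d\ell$ and increases $b$ by less than $d$. There are at most $w(E)/(d\ell)$ replacements.
\end{proof}

\paragraph{The main estimate.} Divisors supported on small points can be counted.

\begin{lemma}\label{lem: count}
Let $W\geq3\ell$ and $\Lambda=\log(W/\ell)$. The number of effective divisors of weight at most $W$ which are supported on small points is at most $\exp(O(W\Lambda^4))$.
\end{lemma}
\begin{proof}
For $\ell\leq t\leq W$, let $\nu(t)$ be the number of small points of weight at most $t$. The exceptional points contribute at most $3d^2\leq e^{3t}$. Any other such point has degree $m\leq t/\ell$, so that $m\leq t$, $\log(2m)\ll\Lambda$ and $\log|\Delta_R|\ll t\Lambda$. By Theorem \ref{thm: couveignes}, there are at most $\exp(O(t\Lambda^4))$ possibilities for its residue field $F$.

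Given $F$, the point is determined by an element $\xi\in F$ with $h_F(\xi)\leq t$ and a root $\eta$ of $f(\xi,y)$. By Lemma \ref{lem: elements} and the bound $d\leq e^t$, there are at most $\exp(O(t))$ choices for these. Hence $\nu(t)\leq\exp(ct\Lambda^4)$ for an absolute constant $c\geq1$.

Put $s=3c\Lambda^4$, and let $R$ run over the small points of weight at most $W$. Grouping them by $j=\lfloor w(R)\rfloor\geq1$, we get
\[
\sum_Re^{-sw(R)}\leq\sum_{j\geq1}e^{c(j+1)\Lambda^4-sj}\leq\sum_{j\geq1}e^{-j}\leq1.
\]
The weight is additive, so the number of divisors in question is at most
\[
e^{sW}\prod_R\big(1-e^{-sw(R)}\big)^{-1}\leq e^{sW+2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm: classes}
Let $k\geq1$ be an integer, let $T\geq0$, and put
\[
W=\sqrt{d(k+d^2)T\ell}+(k+d^2)\ell.
\]
Consider the sums $E$ of distinct non-exceptional closed points with $\deg E=k$, $h(E)\leq T$ and $h'(E)\leq T$. These divisors lie in at most
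\[
\exp\big(O\big(W\log^4(W/\ell)\big)\big)
\]
linear equivalence classes.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem: residual} with $T'=T$, and then apply Proposition \ref{prop: reduction} to $E_1$. This gives
\[
E\sim nD_x+(d_2-1+b)D_y-E'.
\]
Here $n$ does not depend on $E$, we have $0\leq b\ll W/\ell$, and $E'$ is effective of weight $O(W)$ and supported on small points. Lemma \ref{lem: count} bounds the number of pairs $(b,E')$.
\end{proof}

\begin{remark}
If $k$ is less than the gonality of $X$ over $\QQ$, then distinct effective divisors of degree $k$ are inequivalent. Theorem \ref{thm: classes} then bounds the number of non-exceptional points of degree $k$ and bounded height.
\end{remark}

We apply this to sums of $g$ rational points. This is the step where positive genus is essential.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\mathcal S$ be the set of rational points of $C$ of height at most $B$ which lie in the affine chart and have $\partial f/\partial y\neq0$. We regard them as non-exceptional points of $X$. Then $N(C;B)\leq\#\mathcal S+3d^2$, and each $P\in\mathcal S$ has $h(P),h'(P)\leq\log B$. We may assume that $\#\mathcal S\geq2g-1$.

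Let $K_X$ be a canonical divisor. We choose $P_1,\dots,P_g\in\mathcal S$ successively so that
\[
h^0(K_X-P_1-\dots-P_j)=g-j.
\]
Given $P_1,\dots,P_j$ with $j<g$, there is a non-zero regular differential vanishing at these points. It has at most $2g-2$ zeros, and any other point of $\mathcal S$ can serve as $P_{j+1}$. We obtain at least $(\#\mathcal S-2g+2)^g/g!$ divisors $E=P_1+\dots+P_g$, each a sum of distinct points. By Riemann--Roch they all have $h^0(E)=1$, so they are pairwise inequivalent.

Now use Theorem \ref{thm: classes} with $k=g\leq d^2/2$ and $T=g\log B$. In this case
\[
W\ll\sqrt{d^3g\ell\log B}+d^2\ell,\qquad\log(W/\ell)\ll\log\left(d+\frac{\log B}{\ell}\right).
\]
Taking $g$-th roots yields
\[
\#\mathcal S\leq2g+g\exp\left(O\left(\frac Wg\log^4(W/\ell)\right)\right).
\]
Since $d^2\ell/g\geq2\log d$, the factor $g$ and the terms $2g$ and $3d^2$ can be absorbed into the exponential.
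\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: epsilon}]
Put $L=\log B$, $\lambda=\log(d/\epsilon)$ and $A_0=d^3\lambda^8/g$. Let $0<\theta<1/2$ be a constant to be chosen, and apply Theorem \ref{thm: main} with
\[
\ell=\log(dH)+\theta\epsilon^2L/A_0.
\]
Then $L/\ell\leq A_0/(\theta\epsilon^2)$, so $\log(d+L/\ell)\ll\lambda\log(1/\theta)$. The exponent in Theorem \ref{thm: main} is therefore $O(\log^4(1/\theta)(\sqrt{A_0\ell L}+A_0\ell))$. By the inequality of arithmetic and geometric means, it is at most
\[
\frac{\epsilon L}{2}+c'\log^8(1/\theta)\,\frac{A_0\ell}{\epsilon}
\]
for an absolute constant $c'$. Choose $\theta$ so that $c'\theta\log^8(1/\theta)\leq1/2$. The exponent is then at most $\epsilon L+O(A_0\log(dH)/\epsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: uniform}]
If $d\geq\tau^{-1/5}$, use \eqref{eq: ccdn}. Otherwise put $L=\log B$ and $\ell=2\tau L\log(2/\tau)$. Then $\ell\geq\log(dH)$, and
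\[
\sqrt{d^3\ell L}+d^2\ell\ll\tau^{1/5}L\log(2/\tau),\qquad\log(d+L/\ell)\ll\log(2/\tau).
\]
The result follows from Theorem \ref{thm: main}.
\end{proof}

\section{Generators of the Picard group}

Lemma \ref{lem: residual} lowers the weight of a point whose height is large compared with its degree, and Lemma \ref{lem: discriminant} lowers the weight of a point whose discriminant is large. Together they give Theorem \ref{thm: generators}.

\begin{proof}[Proof of Theorem \ref{thm: generators}]
Take $\ell=\log(dH)$. Let $\Gamma\subseteq\Pic X$ be the subgroup generated by the points in the statement, for a large constant $c$. It contains $D_x$ and $D_y$. Suppose that $\Gamma\neq\Pic X$. By Northcott's theorem there are finitely many closed points of bounded weight, so we can choose a closed point $R\notin\Gamma$ of least weight. It is not exceptional. Write $R=(\xi,\eta)$, $m=\deg R$ and $w=w(R)$.

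Every effective divisor of weight less than $w$ lies in $\Gamma$. Hence $R$ is small, by Lemma \ref{lem: discriminant}. For the same reason, the divisor $E_1$ given by Lemma \ref{lem: residual} for $E=R$, $T=h(R)$ and $T'=h'(R)$ has $w(E_1)\geq w$.

The number $\eta$ is a root of the non-zero polynomial $f(\xi,y)$. At every place, $\max(1,|\eta|)$ is at most the largest coefficient of this polynomial divided by the leading one, with an extra factor $2$ at the archimedean places. The product formula gives
\[
h'(R)\leq d_1h(R)+m\log(2\|f\|)\leq4w.
\]
We also have $d\,h(R)\leq w$. Therefore
\[
w\leq w(E_1)\ll\sqrt{\ell(m+d^3)w}+(m+d^2)\ell,
\]
which implies $w\ll(m+d^3)\ell$ with a constant independent of $c$. Now
\[
m\,h_W(1:\xi:\eta)\leq h(R)+h'(R)\leq5w,\qquad\log|\Delta_R|\leq22w+4m\log m.
\]
If $c$ is large enough, then $R$ is one of the generators of $\Gamma$. This is a contradiction.
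\end{proof}

\end{document}
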